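# The optimal rate in the multivariate Komlós–Major–Tusnády theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, the centred counting function of $n$ independent uniform points in $[0,1]^d$ can be coupled with its Gaussian approximation with uniform error $O((\log n)^{d-1})$, and this order is optimal. The best previous upper bounds were $n^{1/3}$ up to logarithms. The same result holds for the Kiefer process and for the Poisson process. For $d=2$ we improve the bound $(\log n)^2$ of Komlós, Major and Tusnády to $(\log n)^{7/4}$.

## 1. Introduction

Put $k=d-1$ and write points of $[0,1]^d$ as $\theta=(t,z)$ with $z\in[0,1]^k$. Let $\operatorname{vol}$ denote the product of the coordinates, $\|\cdot\|$ the supremum norm, and $W$ the Brownian sheet. Inequalities between points are coordinatewise. We consider three classical pairs $(U_n,X)$.

- **(E)** $U_n(\theta)=\sum_{i\le n}(1\{\mathbf x_i\le\theta\}-\operatorname{vol}\theta)$, with $\mathbf x_i$ i.i.d. uniform on $[0,1]^d$. Here $X(\theta)=W(\theta)-\operatorname{vol}(\theta)W(\mathbf 1)$ is the Brownian bridge.
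- **(K)** $U_n(t,z)=S(nt,z)$, where $S(s,z)=\sum_{i\le s}(1\{\mathbf y_i\le z\}-\operatorname{vol}z)$ and the $\mathbf y_i$ are i.i.d. uniform on $[0,1]^k$. Here $X=K$ is the Kiefer process, with covariance $(s\wedge s')(\operatorname{vol}(z\wedge z')-\operatorname{vol}z\operatorname{vol}z')$.
- **(P)** $U_n(\theta)=N_n[0,\theta]-n\operatorname{vol}\theta$, with $N_n$ a Poisson process of intensity $n$, and $X=W$.

The strong approximation problem asks how small a coupling can make $\|U_n-\sqrt nX\|$.

**Previous results.** Komlós, Major and Tusnády [KMT] found the optimal order $\log n$ for $d=1$. For $d=2$ they obtained $(\log n)^2$ in case (K), and Tusnády [Tu] obtained the same bound in case (E); see [CL] for detailed proofs.

For $d\ge3$, to my knowledge, only polynomial upper bounds were known. Following Massart [Ma], Rio [Ri] obtained $n^{1/2-1/(2d)}\sqrt{\log n}$ in case (E). Dedecker, Merlevède and Rio [DMR] obtained $n^{1/3}(\log n)^{O(d)}$ in every dimension, for general distributions. The best lower bound was Beck's $(\log n)^{(d-1)/2}$ [Be]. Recent accounts are in [CY, CMU].

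**New results.** Set
$$\kappa=d-1\quad(d\ge3),\qquad \kappa=7/4\quad(d=2).$$

**Theorem 1.** *Let $d\ge2$, and let $(U_n,X)$ be any of the three pairs.*

*(a) For every $A>0$ there is $C=C(d,A)$ such that, for every $n\ge2$, some coupling satisfies*
$$\mathbb P\big(\|U_n-\sqrt nX\|>C(\log n)^\kappa\big)\le n^{-A}.$$

*(b) There is $c=c(d)>0$ such that, for large $n$, every coupling satisfies*
$$\mathbb P\big(\|U_n-\sqrt nX\|\le c(\log n)^{d-1}\big)\le e^{-cn}.$$

**Corollary 2.** *For $d\ge3$, the infimum of $\mathbb E\|U_n-\sqrt nX\|$ over all couplings has order $(\log n)^{d-1}$. For $d\ge2$, the infinite sequence $(\mathbf y_i)$ can be coupled with one Kiefer process so that*
$$\sup_{s\le n,\,z}|S(s,z)-K(s,z)|=O((\log n)^\kappa)\quad\text{a.s.}$$
*For $d\ge3$ this almost sure rate is optimal.*

This settles the problem for $d\ge3$. For $d=2$ a gap remains between $\log n$ and $(\log n)^{7/4}$. Part (a) is the main contribution. Part (b) is a short consequence of the small ball theorem for the Brownian sheet, which for $d\ge3$ is proved in recent preprints (see Section 7).

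**Method.** Our approach shares some features with the coupling that Holden [H, §3] built for random planar maps. She runs a multidimensional walk in Poisson time, so that different step types become independent Poisson processes. She couples these through their Haar coefficients, and controls the coupling by studying the insertion of one extra jump.

We view $N_n$ as such a walk, with the first coordinate as time and the other coordinates as the step type. There are now too many types to couple separately. We instead replace the jumps by Gaussian noise from left to right. One extra jump at time $\tau$ is reproduced by shifting the Gaussian noise already created before $\tau$. Shifting the Haar coefficients in a suitable order keeps the cost polylogarithmic.

Several other ideas are borrowed. The replacement scheme is Lindeberg's. Bounding a transport cost through a Hermite expansion of a velocity field follows Bonis [Bo]. Moment matching by a law with a Gaussian component appears, for example, in [Zh]. Treating one coordinate as time saves a logarithm in Nikolov's discrepancy bound [Ni].

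**Conventions.** We may assume $n$ is large. Constants $c,C$ depend only on $d$ and $A$, and "w.h.p." means with probability $1-O(n^{-A-1})$. Put
$$L=\lceil\log_2n\rceil,\qquad \mathcal G=([0,1]\cap2^{-L}\mathbb Z)^d,\qquad \delta=n^{-A-d-1}.$$
For a multi-index $a$, $|a|$ is its $\ell^1$ norm. Given an integer $r$, we write $q=\min(r,L)$. Couplings are combined by the usual gluing lemma.

## 2. Three tools

For a real random variable $Y$, define the expected shortfall norm
$$\|Y\|_*=\sup\{\mathbb E(|Y|\zeta):0\le\zeta\le1/\delta,\ \mathbb E\zeta\le1\}.$$
It depends only on the law of $Y$, satisfies Minkowski's integral inequality, and does not increase under conditional expectation. Testing with normalized indicators, and using Hölder's inequality, gives
$$\mathbb P(|Y|>\|Y\|_*)\le\delta,\qquad \|Y\|_*\le\delta^{-1/p}\|Y\|_p.\tag{1}$$

**Lemma 3.** *Let $Y_s,V_s$, $0\le s\le2$, be jointly measurable random vectors in $\mathbb R^{\mathcal G}$ with $\sup_s\mathbb E|V_s|^2<\infty$. Suppose that, for every $\varphi\in C_c^\infty$, the map $s\mapsto\mathbb E\varphi(Y_s)$ is absolutely continuous with derivative $\mathbb E\langle\nabla\varphi(Y_s),V_s\rangle$. Then there is a coupling of $Y_0$ and $Y_2$ such that, for all $\theta\in\mathcal G$,*
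$$\|Y_2(\theta)-Y_0(\theta)\|_*\le\int_0^2\|V_s(\theta)\|_*\,ds.$$

*Proof.* The laws of $Y_s$ form a weakly continuous solution of the continuity equation with the square-integrable velocity field $b_s(x)=\mathbb E[V_s\mid Y_s=x]$. For such a solution, the superposition principle [AGS, Theorem 8.2.1] gives a random absolutely continuous curve $\hat Y$ such that $\hat Y_s$ has the law of $Y_s$ and $\frac d{ds}\hat Y_s=b_s(\hat Y_s)$ for a.e. $s$. Integrate and apply the properties of $\|\cdot\|_*$. ∎

Let $\xi$ be an isonormal Gaussian process on a Hilbert space $H$. Let $I_r$ be the $r$-fold Wiener integral. Thus $\mathbb EI_r(\Theta)^2=r!\|\Theta\|_{\rm HS}^2$ for symmetric tensors $\Theta$, and
$$e^{\xi(h)-|h|^2/2}=\sum_{r\ge0}I_r(h^{\otimes r})/r!.$$
For a bounded linear map $T:H\to\mathbb R^{\mathcal G}$, let $T\xi$ be the vector with coordinates $\xi(T^*e_\theta)$. For a piecewise linear path $\gamma$ in $H$, put
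$$\mathcal V_r[\gamma]=\frac1{r!}\int I_r(\gamma(v)^{\otimes r})\,T\gamma'(v)\,dv.$$

**Lemma 4.** *Let $Y=T\xi+Y'$ with $Y'$ independent of $\xi$. Suppose $\gamma$ starts at $0$ and $T$ maps its endpoint to $u$. Then, for $\varphi\in C_c^\infty$,*
$$\frac{\mathbb E\,\nabla^{r+1}\varphi(Y)[u^{\otimes(r+1)}]}{(r+1)!}=\mathbb E\langle\nabla\varphi(Y),\mathcal V_r[\gamma]\rangle,\tag{2}$$
$$\mathbb E\varphi(Y+u)-\mathbb E\varphi(Y)=\sum_{r\ge0}\mathbb E\langle\nabla\varphi(Y),\mathcal V_r[\gamma]\rangle.\tag{3}$$

*Proof.* Gaussian integration by parts and the Cameron–Martin formula give
$$\mathbb E[g(Y)I_r(h^{\otimes r})]=\mathbb E\nabla^rg(Y)[(Th)^{\otimes r}],\qquad \mathbb Eg(Y+Th)=\mathbb E[g(Y)e^{\xi(h)-|h|^2/2}].$$
Take $h=\gamma(v)$ and $g=\langle\nabla\varphi,T\gamma'(v)\rangle$, and integrate in $v$. For (2), use the symmetry of $\nabla^{r+1}\varphi$. ∎

The next lemma is a simple form of known chaos estimates (compare [La]), with explicit dependence on the degree. Write $\|\Theta\|_{\rm op}=\sup_{|g|\le1}|\langle\Theta,g^{\otimes r}\rangle|$.

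**Lemma 5.** *For $r\ge2$ and a symmetric $r$-tensor $\Theta$ on a finite-dimensional subspace of $H$,*
$$\|I_r(\Theta)\|_*\le C^r(L+r)^{r/2}\big(\|\Theta\|_{\rm op}+L^{-1/2}\|\Theta\|_{\rm HS}\big).$$

*Proof.* Regard $I_r(\Theta)$ as a polynomial $P$ in a standard Gaussian vector $\xi$. The addition formula for Hermite polynomials gives
$$P(\xi+g)=\langle\Theta,g^{\otimes r}\rangle+\sum_{i<r}\binom ri\langle P_i(\xi),g^{\otimes i}\rangle,$$
where $P_i$ is tensor-valued and $\mathbb E|P_i|^2=(r-i)!\|\Theta\|_{\rm HS}^2$.

By Markov's inequality, the set on which $|P_i|^2\le2r\,\mathbb E|P_i|^2$ for all $i<r$ has measure at least $1/2$. By Gaussian isoperimetry, its $\sqrt{2x}$-neighbourhood has measure at least $1-e^{-x}$. On that neighbourhood,
$$|P|\le(2x)^{r/2}\|\Theta\|_{\rm op}+C^r(x+r)^{(r-1)/2}\|\Theta\|_{\rm HS}.$$
So $|P|$ is stochastically dominated by the right side with $x$ a standard exponential variable.

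Now use (1) with $p=2+L/r$. We have $\delta^{-1/p}\le C^r$, and $\|(x+r)^s\|_p\le(L+2r)^s$ for $0<s\le r/2$. ∎

## 3. Haar truncation

Sections 3–5 prove Theorem 1(a) in case (P). Write $\tilde N_n$ for the compensated Poisson measure.

Let $E_j$ be averaging over dyadic intervals of length $2^{-j}$, and let $E_{-1}=0$. For $a\in\mathbb N_0^k$ put $\Delta_a=\bigotimes_i(E_{a_i}-E_{a_i-1})$. These are mutually orthogonal projections on $L^2([0,1)^k)$.

Let $\mathcal R_a$ be the partition into dyadic boxes with sides $2^{-(a_i-1)_+}$. The range of $\Delta_a$ has an orthogonal Haar basis $(h_{a,R})_{R\in\mathcal R_a}$ with $|h_{a,R}|=1_R$. For $R\in\mathcal R_a$ and $R'\in\mathcal R_b$,
$$2^{-|a|}\le|R|\le C2^{-|a|},\qquad |R\cap R'|\le C2^{-|(b-a)_+|}|R|.\tag{4}$$
For each $z$ and $a$ there is a single box $R_a\in\mathcal R_a$ such that
$$\Delta_a1_{[0,z)}=c_ah_{a,R_a},\qquad |c_a|\le1.\tag{5}$$
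Both facts follow by taking products of their one-dimensional versions. Put $f_\ell^z=\sum_{|a|=\ell}\Delta_a1_{[0,z)}$.

Let $M\ge1$ be a constant, to be fixed in Section 5.3. Let $J$ be the largest integer with
$$m:=n2^{-J}\ge ML^{2\kappa-d}.$$
Then $1\le J\le L$ and $mL^k\asymp L^{2\kappa-1}$. For $0\le\ell\le J$ put $w_\ell=2^{\ell-J}$ and $t_\ell=w_\ell\lfloor t/w_\ell\rfloor$. For $\theta=(t,z)\in\mathcal G$ define
$$F_\theta(x,y)=\sum_{\ell=0}^J1_{[0,t_\ell)}(x)f_\ell^z(y),\qquad \rho_\theta=1_{[0,\theta)}-F_\theta.$$

**Lemma 6.** *W.h.p., $|\int\rho_\theta\,d\tilde N_n|+\sqrt n\,|\int\rho_\theta\,dW|\le CL^\kappa$ for all $\theta\in\mathcal G$.*

*Proof.* By (5),
$$|\rho_\theta|\le\sum_{a\in\{0,\dots,L\}^k}1_{B_a},\qquad B_a=[t-2^{|a|-J},t)\times R_a.$$
By (4), $|B_a|\le C2^{-J}$ and
$$\frac{|B_a\cap B_b|}{|B_a|}\le C2^{-(|a|-|b|)_+-|(b-a)_+|}\le C2^{-|a-b|/2}.$$
For $r\ge2$, Minkowski's inequality in $L^{r-1}(B_a)$ therefore gives
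$$n\int|\rho_\theta|^r\le n\sum_a\int_{B_a}\Big(\sum_b1_{B_b}\Big)^{r-1}\le CmL^k(Cq^k)^{r-1}.$$
We have $q^{k(r-1)}\le r^k(rL^{k-1})^{r-2}$ and $r^r\le e^rr!$. So for $|\lambda|\le cL^{1-k}$,
$$\log\mathbb E\exp\Big(\lambda\int\rho_\theta\,d\tilde N_n\Big)\le\sum_{r\ge2}\frac{|\lambda|^r}{r!}\,n\int|\rho_\theta|^r\le CL^{2\kappa-1}\lambda^2.$$
The same bound holds for the Gaussian integral. Since $\kappa\ge k$, we may take $\lambda=\pm cL^{1-\kappa}$. Markov's inequality and a union bound finish the proof. ∎

## 4. The interpolation

Let $u(x,y)=(F_\theta(x,y))_{\theta\in\mathcal G}$. We must couple $\int u\,d\tilde N_n$ with $\sqrt n\int u\,dW$. We first add the same kind of auxiliary noise to both. Let
$$H=\big(L^2[-1,1)\oplus L^2[0,2)\big)\otimes L^2([0,1)^k),\qquad \psi_{\ell,t}=\big(1_{[-1,t_\ell)},\,1_{[t_\ell,t_\ell+w_\ell)}\big),$$
$$(Tg)(t,z)=\sqrt{n/2}\,\sum_{\ell=0}^J\langle g,\psi_{\ell,t}\otimes f_\ell^z\rangle.$$
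For $0\le\tau\le1$, let $H_\tau$ be the subspace of $H$ on which the first component vanishes for $x\ge\tau$. Let $\xi_\tau$ be the restriction of $\xi$ to $H_\tau$, and put $Z=T\xi_0$. Then
$$T\xi_\tau=Z+\sqrt{n/2}\int_{0\le x<\tau}u\,d\xi,$$
and the two terms are independent.

The contribution of negative times to $Z(t,z)$ does not depend on $t$. Therefore
$$\operatorname{Var}\big(Z(t,z)-Z(0,z)\big)\le n\sum_\ell w_\ell\|f_\ell^z\|_2^2\le CmL^k\le CL^{2\kappa-1}.\tag{6}$$

For $\tau,s\in[0,1]$ define, with independent summands,
$$Y_\tau=T\xi_\tau+2\int_{x<\tau}u\,d\tilde N_{n/8}+\int_{x\ge\tau}u\,d\tilde N_n,$$
$$Y_{1+s}=T\xi_1+2\int u\,d\tilde N_{(1-s)n/8}+\sqrt{sn/2}\int u\,dW.$$
Thus $Y_0=Z+\int u\,d\tilde N_n$, while $Y_2$ has the law of $Z+\sqrt n\int u\,dW$. The first stage preserves three moments and makes half of the variance Gaussian. The second stage removes the remaining jumps.

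**Proposition 7.** *If $M$ is large enough, there are piecewise linear paths $\gamma_{\tau,y}$ in $H_\tau$ and $\tilde\gamma_{\tau,y}$ in $H$ with the following properties. They start at $0$, and $T$ maps their endpoints to $u(\tau,y)$. The vectors*
$$V_{\tau,r}=n\int\mathcal V_r[\gamma_{\tau,y}]\,dy,\qquad \tilde V=n\iint\mathcal V_2[\tilde\gamma_{\tau,y}]\,dy\,d\tau$$
*satisfy, for every $\theta\in\mathcal G$,*
$$\sum_{r\ge3}2^r\int_0^1\|V_{\tau,r}(\theta)\|_*\,d\tau\le CL^\kappa,\qquad \|\tilde V(\theta)\|_*\le CL^\kappa.$$

The paths are constructed in Section 5. For fixed $n$ they have bounded length, are piecewise constant in $y$, and are piecewise continuous in $\tau$. Hence the series below converge in $L^2$, uniformly in $\tau$, and have measurable versions.

*Proof of Theorem 1(a) in case (P).* Put $\mathcal L_u\varphi=\varphi(\cdot+u)-\varphi-\langle\nabla\varphi,u\rangle$. Differentiate the Lévy–Khintchine characteristic functions and apply Fourier inversion. With $u=u(\tau,y)$, this gives
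$$\frac d{d\tau}\mathbb E\varphi(Y_\tau)=n\int\mathbb E\Big[\tfrac14\nabla^2\varphi[u,u]+\tfrac18\mathcal L_{2u}\varphi-\mathcal L_u\varphi\Big](Y_\tau)\,dy,$$
$$\frac d{ds}\mathbb E\varphi(Y_{1+s})=n\iint\mathbb E\Big[\tfrac14\nabla^2\varphi[u,u]-\tfrac18\mathcal L_{2u}\varphi\Big](Y_{1+s})\,dy\,d\tau.$$

Apply Lemma 4, on $H_\tau$ in the first line and on $H$ in the second. Note that $\mathcal V_r[2\gamma]=2^{r+1}\mathcal V_r[\gamma]$. In the first line the terms $r=1,2$ cancel. In the second line the term $r=1$ cancels, and by (2) we may use the path $\tilde\gamma$ for the term $r=2$. So Lemma 3 applies with
$$V_\tau=\sum_{r\ge3}(2^{r-2}-1)V_{\tau,r},\qquad V_{1+s}=-\tilde V-\sum_{r\ge3}2^{r-2}\int_0^1V_{\tau,r}\,d\tau.$$
By Proposition 7 and (1), there is a coupling with $\max_{\mathcal G}|Y_2-Y_0|\le CL^\kappa$ w.h.p.

By gluing, we may write $Y_0=Z+\int u\,d\tilde N_n$ and $Y_2=Z'+\sqrt n\int u\,dW$ in this coupling, where $Z'$ has the law of $Z$. Subtract the coordinate $(0,z)$ from the coordinate $(t,z)$. Since $F_{(0,z)}=0$, the bound (6) shows that w.h.p.
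$$\max_{\theta\in\mathcal G}\Big|\int F_\theta\,d\tilde N_n-\sqrt n\int F_\theta\,dW\Big|\le CL^\kappa.$$
Lemma 6 now gives the theorem on $\mathcal G$.

Finally, w.h.p. each coordinate slab of the grid contains $O(L)$ Poisson points, and $\sqrt nW$ oscillates by $O(\sqrt L)$ on each grid cell. The bound therefore extends to $[0,1]^d$. ∎

## 5. Proof of Proposition 7

### 5.1 The path $\gamma_{\tau,y}$

Fix $\tau\in[0,1)$. For each $\ell\le J$ define time profiles in $L^2[-1,1)\oplus L^2[0,2)$ by $p_{\ell,-1}=0$,
$$p_{\ell,j}=\big(2^j1_{[\tau-2^{-j},\tau)},\,0\big)\qquad(0\le j<J-\ell),$$
$$p_{\ell,J-\ell}=w_\ell^{-1}\Big(1_{[\tau-w_\ell,\tau)},\ -\big(1-\tfrac{\tau-\tau_\ell}{w_\ell}\big)1_{[\tau_\ell,\tau_\ell+w_\ell)}\Big).$$
Then $|p_{\ell,j}|^2\le2^{j+1}$. Checking the cases $t_\ell>\tau_\ell$, $t_\ell=\tau_\ell$ and $t_\ell<\tau_\ell$ gives
$$\langle p_{\ell,J-\ell},\psi_{\ell,t}\rangle=1\{\tau<t_\ell\}.\tag{7}$$

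Put $\chi_{\ell,j}(\tau,t)=\langle p_{\ell,j}-p_{\ell,j-1},\psi_{\ell,t}\rangle$. This is a difference of two numbers in $[0,1]$. For $j\ge1$ it vanishes unless $t_\ell\le\tau\le t_\ell+2^{1-j}$. Hence, for all $j\ge0$,
$$\int_0^1|\chi_{\ell,j}(\tau,t)|\,d\tau\le2^{1-j}.\tag{8}$$

Let $D_\ell^y=\sum_{|b|=\ell}\sum_{R\in\mathcal R_b}h_{b,R}(y)h_{b,R}/|R|$, so that $\langle D_\ell^y,f_{\ell'}^z\rangle=1\{\ell=\ell'\}f_\ell^z(y)$. The path has the form
$$\gamma_{\tau,y}=\sqrt{2/n}\,\sum_{\ell=0}^Jp_\ell\otimes D_\ell^y,$$
where every $p_\ell$ starts at $0$. The *move* $(\ell,j)$, for $j\ge0$ and $\ell+j\le J$, changes $p_\ell$ linearly from $p_{\ell,j-1}$ to $p_{\ell,j}$. We perform the moves one at a time, **in increasing order of $j+3\ell/4$**, breaking ties by a fixed rule. The path lies in $H_\tau$. By (7), $T$ maps its endpoint to $u(\tau,y)$.

Fix an instant during the move $(\ell,j)$, and put $\eta=2^{\ell+j-J}\le1$. The ordering ensures that, for every $\ell'$,
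$$|p_{\ell'}|^2\le2\min\big(2^{J-\ell'},\,2^{j+3(\ell-\ell')/4}\big).$$
So the current point of the path can be written as
$$\gamma(y)=\sum_{|b|\le J}\sigma_b\sum_{R\in\mathcal R_b}h_{b,R}(y)e_{b,R},\qquad \sigma_b^2\le\frac4m\min\big(1,\,\eta2^{(|b|-\ell)/4}\big).\tag{9}$$
Here the $e_{b,R}$ are orthonormal, and neither they nor the $\sigma_b\ge0$ depend on $y$.

The contribution of this move to $V_{\tau,r}(t,z)$ is the average, over the move, of
$$\frac{n\,\chi_{\ell,j}(\tau,t)}{r!}\,I_r(\Theta),\qquad \Theta=\int f_\ell^z(y)\,\gamma(y)^{\otimes r}\,dy.\tag{10}$$

### 5.2 The tensor estimate

**Lemma 8.** *For $r\ge3$, with $C$ independent of $M$,*
$$\|\Theta\|_{\rm op}+L^{-(k-1)/2}\|\Theta\|_{\rm HS}\le2^{-\ell}\eta^{3/2}(Cq^k/m)^{r/2}.$$

*Proof.* Let $\omega(a)=2^{-|a|/(8r)}$ on $\mathbb Z^k\cap[-L,L]^k$, and $\omega=0$ elsewhere. Then $\|\omega\|_2^2\le\|\omega\|_1\le Cq^k$. Put $\varepsilon=m^{-1/2}\eta^{3/(2r)}$.

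Since $\min(1,x)\le x^{3/r}$, (9) gives $\sigma_b\le2\varepsilon\,2^{3(|b|-\ell)/(8r)}$. For $|a|=\ell$ we have $|b|-\ell=|(b-a)_+|-|(a-b)_+|$. Therefore
$$\sigma_b\,2^{-|(b-a)_+|/(2r)}\le2\varepsilon\,\omega(a-b).\tag{11}$$
Below, $L^r$ norms on boxes use normalized Lebesgue measure, and $R_a$ is as in (5).

*Operator norm.* Let $|g|\le1$ and $G(b)=(\sum_R\langle g,e_{b,R}\rangle^2)^{1/2}$, so that $\|G\|_2\le1$. The boxes of $\mathcal R_b$ are disjoint. Hence (4) and (11) give
$$\|\langle\gamma(\cdot),g\rangle\|_{L^r(R_a)}\le C\sum_b\sigma_b2^{-|(b-a)_+|/r}G(b)\le C\varepsilon\,(\omega*G)(a).$$
We have $\|\omega*G\|_\infty\le\|\omega\|_2$ and $\|\omega*G\|_2\le\|\omega\|_1$. By (5), it follows that
$$|\langle\Theta,g^{\otimes r}\rangle|\le2^{-\ell}(C\varepsilon)^r\sum_a(\omega*G)(a)^r\le2^{-\ell}(C\varepsilon)^r\|\omega\|_2^{r-2}\|\omega\|_1^2.$$
This is at most $2^{-\ell}(C\varepsilon)^rq^{kr/2+k}$.

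*Hilbert–Schmidt norm.* Put $\Gamma(y,y')=\langle\gamma(y),\gamma(y')\rangle$. Then
$$\|\Theta\|_{\rm HS}^2=\iint f_\ell^z(y)f_\ell^z(y')\Gamma(y,y')^r\,dy\,dy',$$
$$|\Gamma(y,y')|\le\sum_b\sigma_b^2\,1\{y,y'\text{ lie in the same box of }\mathcal R_b\}.$$
Let $y\in R_a$ and $y'\in R_{a'}$ be independent and uniform, with $|a|=|a'|=\ell$. Apply (4) to each point and take the geometric mean. This shows that the event in braces has probability at most $C2^{-(|(b-a)_+|+|(b-a')_+|)/2}$. By (11),
$$\|\Gamma\|_{L^r(R_a\times R_{a'})}\le C\varepsilon^2(\omega*\omega)(a-a').$$
There are at most $CL^{k-1}$ choices of $a$. Thus
$$\|\Theta\|_{\rm HS}^2\le4^{-\ell}(C\varepsilon^2)^rL^{k-1}\|\omega\|_2^{2(r-1)}\|\omega\|_1^2\le4^{-\ell}(C\varepsilon^2)^rL^{k-1}q^{kr+k}.$$
In both estimates, the extra factor $q^k\le r^k$ is absorbed into $C^r$. ∎

### 5.3 Summing over the moves

We use the elementary facts
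$$r!\ge(r/e)^r,\qquad \frac{(L+r)q^k}{r^2}\le2Lq^{k-2},\qquad n2^{-j-\ell}=\frac m\eta,\qquad \sum_{\ell+j\le J}\eta^{1/2}\le CL.$$
Combining them with (8), (10) and Lemmas 5 and 8 gives
$$\int_0^1\|V_{\tau,r}(\theta)\|_*\,d\tau\le CLm\Big(\frac{C_1Lq^{k-2}}m\Big)^{r/2}\big(1+L^{(k-2)/2}\big),\tag{12}$$
where $C_1\ge1$ does not depend on $M$. Fix $M=16C_1$.

If $k\ge2$, then $m\ge ML^{k-1}$, and the right side of (12) is at most
$$CLm\,4^{-r}(q/L)^{(k-2)r/2}L^{(k-2)/2}\le CL^k4^{-r}r^{(k-2)/2}.$$
If $k=1$, then $m\ge ML^{3/2}$, and for $r\ge3$ it is at most
$$CLm\,4^{-r}L^{-r/4}\le CL^{7/4}4^{-r}.$$
Multiplying by $2^r$ and summing proves the first bound of Proposition 7.

### 5.4 The third-moment term

We now use the Haar notation in dimension $d$. We view $L^2([0,1)^d)$ as part of the first component of $H$. The function $1_{[0,t_\ell)}$ is constant on dyadic intervals of length $2^{\ell-J}$, so (5) gives
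$$F_\theta=\sum_{a\in\mathbb N_0^d,\ |a|\le J}c_ah_{a,R_a},\qquad |c_a|\le1.$$
For $0\le i\le J$ and $0\le v\le1$, let
$$\Pi_{i,v}=\sum_{|b|<i}\Delta_b+v\sum_{|b|=i}\Delta_b.$$
Let $\tilde\gamma_{\tau,y}$ be $\sqrt{2/n}$ times the kernel of $\Pi_{i,v}$ at the point $(\tau,y)$, traversed in order of increasing $i+v$. This path starts at $0$. Since $\Pi_{J,1}F_\theta=F_\theta$, the map $T$ sends its endpoint to $u(\tau,y)$.

By definition $\tilde V(\theta)=I_2(\Theta)$, where, as an operator,
$$\Theta=\sum_{|a|\le J}c_a\int_0^1\Pi_{|a|,v}\,h_{a,R_a}\,\Pi_{|a|,v}\,dv,$$
and $h_{a,R_a}$ acts by multiplication.

For $|b|\le|a|$ we have $|(a-b)_+|\ge|a-b|/2$. So (4) gives
$$\|1_{R_a}\Delta_b\|_{\rm op}^2=\max_{R\in\mathcal R_b}\frac{|R\cap R_a|}{|R|}\le C2^{-|a-b|/2},\qquad \|1_{R_a}\Delta_b\|_{\rm HS}^2=\sum_{R\in\mathcal R_b}\frac{|R\cap R_a|}{|R|}\le C.$$
Hence, for $|b|,|b'|\le|a|$,
$$\|\Delta_bh_{a,R_a}\Delta_{b'}\|_{\rm HS}\le C\min\big(2^{-|a-b|/4},2^{-|a-b'|/4}\big)\le C2^{-(|a-b|+|a-b'|)/8}.$$
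Only such $a$ contribute to $\Delta_b\Theta\Delta_{b'}$, each with a coefficient of modulus at most $1$. Summing over $a$ gives
$$\|\Delta_b\Theta\Delta_{b'}\|_{\rm HS}\le C2^{-|b-b'|/16}.$$
Schur's test now gives $\|\Theta\|_{\rm op}\le C$, and summing squares gives $\|\Theta\|_{\rm HS}^2\le CL^d$. By Lemma 5,
$$\|\tilde V(\theta)\|_*\le CL^{(d+1)/2}\le CL^\kappa.$$
This proves Proposition 7. ∎

## 6. Removing the Poisson time

Let $\nu\in\{n,2n\}$. Call a nondecreasing function $\Lambda$ on $[0,1]$ with $\Lambda(0)=0$ *regular* if
$$|\Lambda(t)-\Lambda(s)-\nu(t-s)|\le C\big(\sqrt{\nu(t-s)L}+L\big)\quad\text{for all }s<t.\tag{13}$$

**Lemma 9.** *Let $\Lambda$ be a random nondecreasing function with $\Lambda(0)=0$ that is regular w.h.p. There are Kiefer processes $K$ and $K'$, each independent of $\Lambda$, such that w.h.p.*
$$\sup_{t,z}|K(\Lambda(t),z)-K'(\nu t,z)|\le CL^{3/2}.$$

*Proof.* Condition on $\Lambda$. Build $K(\Lambda(t),\cdot)$ for $t\in2^{-L}\mathbb Z\cap[0,1]$ by Lévy's dyadic construction. This uses independent copies of $K(1,\cdot)$: one copy $B_\emptyset$ for the endpoint, and one copy $B_I$ for each dyadic interval $I$.

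The coefficient of $B_\emptyset$ at time $t$ is
$$g(\alpha_1,\alpha_2)=\frac{\alpha_1^2}{\sqrt{\alpha_1^2+\alpha_2^2}},$$
where $\alpha_1^2,\alpha_2^2$ are the increments of $\Lambda$ over $[0,t]$ and $[t,1]$. If $I=[s_0,s_2]$ has midpoint $s_1$ and $s_0\le t\le s_1$, the coefficient of $B_I$ is
$$g(\alpha_1,\alpha_2)\,\frac{\alpha_3}{\sqrt{\alpha_1^2+\alpha_2^2+\alpha_3^2}},$$
where the $\alpha_i^2$ are now the increments over $[s_0,t]$, $[t,s_1]$ and $[s_1,s_2]$. The right half of $I$ is symmetric, and the coefficient vanishes outside the interior of $I$. We read $0/0$ as $0$.

Both expressions are Lipschitz in $\alpha$. Indeed, $g$ is homogeneous of degree one and smooth away from $0$, and $g\le\|\alpha\|_2$, while the second factor has gradient at most $1/\|\alpha\|_2$.

Build $K'(\nu t,\cdot)$ in the same way from the same copies, and complete both to Kiefer processes. Their conditional laws do not depend on $\Lambda$, so each is independent of $\Lambda$.

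If (13) holds, then
$$\big|\sqrt{\Lambda(t)-\Lambda(s)}-\sqrt{\nu(t-s)}\big|\le C\sqrt L.$$
So corresponding coefficients differ by $O(\sqrt L)$. At most $L+1$ copies contribute at each grid time. The difference at that time thus has the law of $\sigma K(1,\cdot)$ with $\sigma\le CL$. The Gaussian tail of $\|K(1,\cdot)\|$ gives the bound at all grid times w.h.p.

Between neighbouring grid times both clocks advance by $O(L)$. W.h.p. both processes change by only $O(L)$ over all these intervals. ∎

*Proof of Theorem 1(a) in case (K).* Take the coupling of case (P) with intensity $\nu=2n$. Order the points by their first coordinates, and let $N(t)$ count those with first coordinate at most $t$. Their remaining coordinates, extended by further independent points, form an i.i.d. uniform sequence $(\mathbf y_i)$. We have
$$S(N(t),z)=U_\nu(t,z)-\operatorname{vol}(z)\,U_\nu(t,\mathbf 1).$$
Put
$$K'(\nu t,z)=\sqrt\nu\,\big(W(t,z)-\operatorname{vol}(z)W(t,\mathbf 1)\big),$$
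$$\Lambda_0(t)=\nu t+\sqrt\nu\,W(t,\mathbf 1),\qquad \Lambda(t)=\max_{s\le t}\Lambda_0(s).$$
Then $K'$ is a Kiefer process independent of $\Lambda$. Since $N$ is nondecreasing, $\|N-\Lambda\|\le\|N-\Lambda_0\|$. So w.h.p., uniformly in $t$ and $z$,
$$|S(N(t),z)-K'(\nu t,z)|+|N(t)-\Lambda(t)|\le CL^\kappa.$$

W.h.p. the increments of $\Lambda_0$ satisfy (13). This forces $0\le\Lambda-\Lambda_0\le CL$, so $\Lambda$ is regular and $\Lambda(1)\ge n$. Attach $K$ by Lemma 9. Since $|S(s,z)-S(s',z)|\le|s-s'|+1$ and $\kappa\ge3/2$, w.h.p.
$$\sup_{t,z}|S(\Lambda(t),z)-K(\Lambda(t),z)|\le CL^\kappa.$$
The range of the continuous function $\Lambda$ contains $[0,n]$, and $n^{-1/2}K(n\,\cdot,\cdot)$ is a Kiefer process. This proves case (K). ∎

*Proof of Theorem 1(a) in case (E).* Let $\Lambda$ be the counting function of $n$ independent uniform points of $[0,1]$. By Bernstein's inequality it is regular w.h.p., with $\nu=n$. By [KMT] there is a Brownian bridge $\beta$ with
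$$\sup_t|\Lambda(t)-nt-\sqrt n\beta(t)|\le CL\quad\text{w.h.p.}$$
Take $K,K'$ from Lemma 9, conditionally independent of $\beta$ given $\Lambda$. Attach $(\mathbf y_i)$ to $K$ by case (K), conditionally independently of the rest. Then $(\mathbf y_i)$ is independent of $\Lambda$, and $K'$ is independent of $\beta$.

Pairing the $i$-th jump time of $\Lambda$ with $\mathbf y_i$ gives, after random relabelling, a uniform sample in $[0,1]^d$. For this sample,
$$U_n(t,z)=S(\Lambda(t),z)+\operatorname{vol}(z)(\Lambda(t)-nt).$$
W.h.p. this is uniformly within $CL^\kappa$ of $K'(nt,z)+\sqrt n\operatorname{vol}(z)\beta(t)$. The latter is a centred Gaussian process with covariance $n(\operatorname{vol}(\theta\wedge\theta')-\operatorname{vol}\theta\operatorname{vol}\theta')$, as required. ∎

## 7. The lower bound and the corollary

We use the following theorem: for $d\ge2$ and all small $\epsilon>0$,
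$$\mathbb P(\|W\|\le\epsilon)\le\exp\big(-c\,\epsilon^{-2}(\log1/\epsilon)^{2d-1}\big).\tag{14}$$
For $d=2$ it is due to Talagrand [Ta]. For $d\ge3$ it is due to Neumayer and Ullrich; see [BNU, Theorem 1.1], and [We] for another proof. We combine it with the counting argument that links small ball probabilities to quantization [DFMS].

*Proof of Theorem 1(b).* In case (E), $W$ is the sum of $X$ and the independent process $\operatorname{vol}(\theta)W(\mathbf 1)$. In case (K), it is the sum of $X$ and the independent process $\operatorname{vol}(z)W(t,\mathbf 1)$. Each added process has norm at most $\epsilon$ with probability at least $e^{-C/\epsilon^2}$. So (14) holds for $X$ in all three cases, with a smaller $c$.

Consider the grid of mesh $n^{-2}$. Outside an event of probability $e^{-cn}$, the sample has at most $2n$ points and $\sqrt nX$ oscillates by at most $1$ on every cell.

The restriction of $U_n$ to the grid is determined by the cells containing the sample points. With at most $2n$ points, it takes at most $e^{Cn\log n}$ values. Extend each value to a function that is constant on cells.

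If $\|U_n-\sqrt nX\|\le D$ and the exceptional event does not occur, then $\sqrt nX$ is within $D+1$ of one of these deterministic functions. By Anderson's inequality, a translated ball has no more Gaussian mass than the centred ball. Hence
$$\mathbb P(\|U_n-\sqrt nX\|\le D)\le e^{-cn}+e^{Cn\log n}\,\mathbb P\big(\|X\|\le(D+1)/\sqrt n\big).$$
Take $D=c_0(\log n)^{d-1}$. For large $n$, (14) bounds the last probability by $\exp(-c\,c_0^{-2}n\log n)$. Choosing $c_0$ small proves (b). ∎

*Proof of Corollary 2.* The variables $\|U_n\|$ and $\sqrt n\|X\|$ have $L^2$ norms $O(n)$. So Theorem 1(a) with $A=2$, together with Cauchy–Schwarz on the exceptional event, gives the upper bound on the expectation. Theorem 1(b) gives the lower bound.

For the almost sure statement, concatenate independent couplings from case (K) on consecutive blocks of lengths $2^{2^i}$. By Borel–Cantelli, the error accumulated by the end of block $i$ is almost surely
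$$O\Big(\sum_{j\le i}2^{j\kappa}\Big)=O(2^{i\kappa}).$$
Every $n$ in block $i$ satisfies $\log_2n\ge2^{i-1}$, which gives the stated rate. For optimality, Theorem 1(b) and Borel–Cantelli show that under any coupling the supremum almost surely exceeds $c(\log n)^{d-1}$ for all large $n$. ∎
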